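\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\hL}{\widehat L}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title[Cohomologically hyperbolic automorphisms]{The Kawaguchi--Silverman conjecture for cohomologically hyperbolic automorphisms}
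\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a cohomologically hyperbolic automorphism of a projective variety of any dimension. We show that, on a generically finite cover, the first dynamical degree of $f$ is carried by a factor which either is an abelian variety or has only two multipliers $\lambda$ and $\lambda^{-1}$. As a consequence, we prove the Kawaguchi--Silverman conjecture for all such automorphisms.
\end{abstract}

\maketitle

\section{Introduction}
Varieties are of characteristic zero unless otherwise stated. Let $f$ be an automorphism of an $n$-dimensional projective variety $X$ with an ample divisor $H$. Its \textit{dynamical degrees} and \textit{multipliers} are
$$\lambda_i(f):=\lim_{j\to\infty}\big((f^{j*}H)^i\cdot H^{n-i}\big)^{1/j},\qquad \mu_i(f):=\lambda_i(f)/\lambda_{i-1}(f).$$
One has $\mu_1\ge\dots\ge\mu_n$ and $\prod\mu_i=1$. We call $f$ \textit{cohomologically hyperbolic} if no multiplier equals $1$, i.e., if one dynamical degree exceeds all the others.

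A basic aim of the subject is to find the building blocks of automorphisms of positive entropy. For abelian groups of the maximal rank $n-1$ allowed by Dinh and Sibony \cite{DS04}, the equivariant minimal model program leads to a torus quotient, provided that $X$ is not rationally connected. This is due to Zhang \cite{Zha16} for projective varieties and to Zhong \cite{Zho} for K\"ahler threefolds. Their program is guided by a nef and big sum of eigenclasses, which a single automorphism is not known to provide. The lack of such a class is also an obstacle to the following conjecture.

\begin{conjecture}[Kawaguchi--Silverman \cite{KS16a}]\label{conj}
Suppose that $(X,f)$ is defined over $\overline\Q$ and that $x\in X(\overline\Q)$ has a Zariski dense orbit. Then the arithmetic degree $\alpha_f(x):=\lim_j\max\{1,h_H(f^j(x))\}^{1/j}$ equals $\lambda_1(f)$.
\end{conjecture}

For automorphisms, the known cases include surfaces \cite{Kaw08}, abelian varieties \cite{KS16b,Sil17} and hyperk\"ahler manifolds \cite{LS21}. Song, Xie and Yang proved that $\alpha_f(x)$ is always one of the multipliers $\mu_i(f)\ge1$ \cite[Theorem 1.1]{SXY}. This settles the case where these multipliers all coincide (cf.~\cite{MW} for related results on rational maps). Our first theorem allows any number of distinct expanding multipliers.

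\begin{theorem}\label{thm-ksc}
Conjecture \ref{conj} holds for every cohomologically hyperbolic automorphism of a projective variety over $\overline\Q$.
\end{theorem}

It follows from a structure theorem, in which $X$ may be rationally connected and $f$ may preserve fibrations.

\begin{theorem}\label{thm-main}
Let $f$ be a cohomologically hyperbolic automorphism of a complex projective variety $X$. With $f$ replaced by an iterate, there are smooth projective varieties with automorphisms $(X',f')$, $(V,g)$ and equivariant surjective morphisms $X\leftarrow X'\to V$ such that $X'\to X$ is generically finite, $\lambda_1(g)=\lambda_1(f)=:\lambda$, and one of the following holds.
\begin{enumerate}
\item $V$ is an abelian variety.
\item Half of the multipliers of $g$ equal $\lambda$ and the other half equal $\lambda^{-1}$.
\end{enumerate}
\end{theorem}

Case (2) occurs for surfaces and for hyperk\"ahler manifolds. If $n=3$, then $V$ is an abelian threefold, because an invariant fibration in curves contributes the multiplier $1$. This applies to the cohomologically hyperbolic elements of the groups studied in \cite{Zho}, also in the rationally connected case left aside there.

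\begin{remark}[The method and its sources]
\leavevmode
\begin{enumerate}
\item We run no minimal model program. We take one nef eigenclass $D$, of numerical dimension less than $n/2$, and study $H+aD$ as $a\to\infty$. If its Seshadri constant is as large as its volume permits, then $T_X$ is almost flat away from the periodic divisors (Section \ref{sec-curv}). A gap argument then makes $df$ triangular (Section \ref{sec-tri}), and this produces an abelian variety.
\item Proposition \ref{pro-gap} builds on the differentiation method of \cite{EKL95} and on the fibrations attached to small Seshadri constants by Nakamaye and by Hwang and Keum \cite{HK03}. Proposition \ref{pro-frob} adapts the Frobenius comparison along the diagonal in the work \cite{OAI} on abundance. Lemma \ref{lem-leaf} is a geometric form of the one-basedness of Chatzidakis and Hrushovski \cite{CH99}, proved with jets as in \cite{PZ03}. The group in Section \ref{sec-tri} is a difference Galois group, analogous to Zimmer's algebraic hull.
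\item Hyperbolicity is essential in Lemma \ref{lem-mobile}. We do not settle Conjecture \ref{conj} when some multiplier equals $1$.
\end{enumerate}
\end{remark}

\section{Preliminaries}
We follow \cite{Laz04}. For real divisor classes, $M\le M'$ means that $M'-M$ is pseudo-effective, after pulling back to a common birational model if necessary. We write $P_\sigma+N_\sigma$ for the divisorial Zariski decomposition \cite{Nak04}. The number of components of $N_\sigma$ is at most the Picard number. A pseudo-effective class is \textit{mobile} if $N_\sigma=0$. \textit{Movable} curve classes are those which are non-negative on effective divisors \cite{BDPP13}. Siu's inequality states that
$$P\le n\,\frac{P\cdot A^{n-1}}{A^n}\,A$$
for $A$ nef and big and $P$ nef, hence also for $P$ mobile.

In order to treat generic fibres, we allow $f$ to act on the ground field.

\begin{definition}
Let $k\cong\C$ be a field with an automorphism $\sigma$. An \textit{extension} of $k$ means an algebraically closed extension of finite transcendence degree, together with an extension of $\sigma$.
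\begin{enumerate}
\item A \textit{system} is a smooth projective $k$-variety $X$ with a scheme automorphism $f$ inducing $\sigma$. It is \textit{complex} if $k=\C$ and $\sigma=\mathrm{id}$.
\item A \textit{factor} of $X$ is the target of an equivariant dominant rational map of systems. A \textit{cover} is an equivariant generically finite surjection $X'\to X$.
\item A \textit{leaf} of $X$ is a positive-dimensional irreducible periodic subvariety of $X_{k'}$, for some extension $k'$, whose projection to $X$ is dominant.
\item $X$ is \textit{hyperbolic} if $f^{j*}H+f^{-j*}H\ge 3H$ for some $j>0$.
\item $X$ is \textit{triangular} if, after passing to an iterate, an extension and a cover, the rational $1$-forms have a basis $\omega_1,\dots,\omega_n$ with $f^*\omega_i-\omega_i\in\sum_{l<i}k(X)\omega_l$.
\end{enumerate}
\end{definition}

We freely replace $f$ by iterates and invariant varieties by their functorial resolutions. Every $f$-stable finite extension of $k(X)$ gives a cover. The base of an invariant rational fibration is a factor, as one sees by taking its closure in the Chow variety. Its geometric generic fibre is a leaf or a point. A leaf of a leaf is a leaf, and a leaf of a triangular system is triangular.

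For a fibration of complex systems, the multipliers of the total space are those of the base together with those of the generic fibre \cite{DN11}. We call this the product formula.

\begin{lemma}\label{lem-hyp}
A cohomologically hyperbolic complex system is hyperbolic. If $X$ is hyperbolic, then so are its covers, and so is every periodic subvariety of $(X^r)_{k'}$ which dominates each of the $r$ copies of $X$.
\end{lemma}
\begin{proof}
Put $s_j:=f^{j*}H+f^{-j*}H$. If $1$ is not a multiplier, a theorem of Xie (see \cite[Theorem 2.2]{SXY}) gives a big class in the image of $f^*-1$. Summing its iterates, we get $s_j\ge c\sum_{0\le i<j}s_i$ with $c>0$. Hence $s_j\ge3H$ for large $j$.

If $s_1\ge 3H$, then $s_{j+1}+s_{j-1}\ge 3s_j$, so $s_j\ge2^jH$. Thus hyperbolicity can be tested on any big class, and it passes to covers. Moreover, $s_j-3H$ is big for $j\ge2$, so its pull-backs restrict to pseudo-effective classes on the given subvariety.
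\end{proof}

\begin{notation}\label{not-L}
Let $X$ be a hyperbolic system of dimension $n$. Let $D$ be a nef class, possibly zero, with $f^*D=\lambda D$ and $\lambda>1$. For $a\ge1$, put
$$L:=H+aD,\qquad \deg M:=M\cdot L^{n-1}/L^n.$$
After iterating $f$, we have $f^{j*}L+f^{-j*}L\ge2^jL$ for all $a$ and $j$. The letters $c,C$ denote positive constants independent of $a$, which may change from line to line.
\end{notation}

\begin{lemma}\label{lem-mobile}
If $M$ is an invariant class and $L+M$ is mobile, then $\deg(L+M)\le C$, and hence $L+M\le CL$. In particular:
\begin{enumerate}
\item An invariant mobile class is zero. So an equivariant rational map from $X$ to a projective space with a semilinear action is constant.
\item The periodic prime divisors are numerically independent.
\end{enumerate}
\end{lemma}
\begin{proof}
For $A$ nef and big on a birational model, put
$$d_j(A):=\vol(f^{j*}A+f^{-j*}A)/\vol(A).$$
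This is comparable to the largest normalized degree of $f^{2j}$. So $d_{i+j}\le Cd_id_j$ with $C$ depending only on $n$, by \cite[Theorem 1]{Dan20}.

Suppose that the assertion fails. After rescaling, we find mobile classes $M_i+\epsilon_iL_i$ of degree $1$, where $M_i$ is invariant, $L_i=H+a_iD$ and $\epsilon_i\to0$. Choose nef classes $P_i\le M_i+2\epsilon_iL_i$ on blow-ups, with $1\le\deg P_i\le2$. By Siu's inequality, $M_i\le nL_i$ and $P_i\le2nL_i$. Put $\delta_j:=\limsup_id_j(L_i)<\infty$ and $\delta:=\lim\delta_j^{1/j}$.

For fixed $t$, the classes $A_i:=L_i+tP_i$ are uniformly comparable to $L_i$. So the sequence $\limsup_id_j(A_i)$ also has growth rate $\delta$. By submultiplicativity it is at least $c\delta^j$, with $c$ independent of $t$. Now take $t=2^j$. Since $M_i$ is invariant, for large $i$ we have
$$f^{j*}A_i+f^{-j*}A_i\le C(f^{j*}L_i+f^{-j*}L_i),\qquad \vol(A_i)\ge2^j\vol(L_i).$$
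Thus $\delta^j\le C2^{-j}\delta_j$ for all $j$, which is absurd.

For (1), apply the bound to $H+tM$ and let $t\to\infty$. For (2), note that a relation would give a non-zero mobile class fixed by an iterate.
\end{proof}

Let $E$ be the sum of the periodic prime divisors. We may assume that $f$ fixes each of them. Write $M\preceq M'$ if $M\le M'+tE$ for some $t$. A movable class orthogonal to $E$ is called \textit{admissible}. By duality, a class which is non-negative on all admissible classes becomes $\succeq0$ after adding any big class.

\begin{lemma}\label{lem-order}
For $t>0$, the following hold.
\begin{enumerate}
\item If $M$ is invariant and $M\succeq-tL$, then $M\preceq CtL$.
\item If $\Delta$ is pseudo-effective, then $\Delta\preceq C(\deg\Delta)L$.
\item If $\Delta\preceq tL$ is effective and has no periodic component, then $\deg\Delta\le Ct$.
\end{enumerate}
\end{lemma}
\begin{proof}
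(1) We may assume $L+M\ge0$. Let $\rho$ be the Picard number, and choose $C$ such that $Cf^{i*}L-L$ is nef for $0\le i\le\rho$. Then $f^{i*}N_\sigma(CL+M)\le N_\sigma(L+M)$. The right side has at most $\rho$ components, so $N_\sigma(CL+M)$ is supported on $E$. Now apply Lemma \ref{lem-mobile} to $P_\sigma(CL+M)$.

(2) Up to sign, write the characteristic polynomial of $f^*$ as $\chi_+-\chi_-$, where $\chi_\pm$ have non-negative coefficients and no common monomial, and $\chi_+(0)=1$. For a non-periodic prime divisor $\Delta$, the divisors $\chi_\pm(f^*)\Delta$ are numerically equivalent and have no common component. Hence, for every effective $\Delta$ without periodic component, $\Delta':=\chi_+(f^*)\Delta\ge\Delta$ is mobile and $\deg\Delta'\le C\deg\Delta$. Siu's inequality gives (2) for effective classes. The general case follows by adding $(\deg\Delta)L$.

(3) We have $\Delta'\le CtL+sE$ for some $s\ge0$. As $\Delta'$ is mobile, $\Delta'\le P_\sigma(CtL+sE)$. The last class is $CtL$ plus an invariant class, so Lemma \ref{lem-mobile} applies.
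\end{proof}

\begin{lemma}\label{lem-leaf}
Every leaf $B$ of a hyperbolic system $X$ is the image of the geometric generic fibre of an invariant fibration on a cover of $X$.
\end{lemma}
\begin{proof}
Let $S$ be the closure over $k$ of the Chow point of $B$, and $\mathcal U\subset S\times X$ the universal family. We must show that $\mathcal U\to X$ is generically finite. For large $r$, the main component $\mathcal U_r$ of the $r$-th fibre power of $\mathcal U/S$ is generically finite onto its image in $X^r$. So it is hyperbolic by Lemma \ref{lem-hyp}.

Let $\Phi$ be a component of the fibre of the first projection $\mathcal U_r\to X$ over the geometric generic point $\eta$. It is hyperbolic as well. Taking the $l$-jet at $\eta$ of a member of the family defines an equivariant rational map from $\Phi$ to a Grassmannian of quotients of $\cO_\eta/\mathfrak m_\eta^{l+1}$. By Lemma \ref{lem-mobile}, this map is constant for every $l$. Hence the fibre of $\mathcal U$ over $\eta$ is finite.
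\end{proof}

The last two lemmas of this section serve to recognize abelian varieties.

\begin{lemma}[{cf.~\cite{Xie}}]\label{lem-saddle}
The saddle periodic points of a cohomologically hyperbolic complex system are Zariski dense.
\end{lemma}
\begin{proof}
Let $\lambda_p$ be the largest dynamical degree, and put $h:=\log\max(\lambda_{p-1},\lambda_{p+1})$. By the Gromov--Yomdin theorem, there is an ergodic measure of entropy greater than $h$. It is hyperbolic \cite{DT08}, so saddle periodic points accumulate at every point of its support \cite{Kat80}. On a periodic subvariety of codimension $e\ge1$, the $j$-th dynamical degree is at most $\min(\lambda_j,\lambda_{j+e})$. The entropy there is thus at most $h$, and the measure does not charge the subvariety.
\end{proof}

A vector bundle is \textit{unipotent} if it is an iterated extension of trivial line bundles. On a variety without non-constant regular functions, such bundles form a neutral Tannakian category with pro-unipotent group \cite{Nor82}.

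\begin{lemma}\label{lem-unip}
Let $X$ be a cohomologically hyperbolic complex system. If $T_U$ is unipotent for some dense invariant Zariski open set $U$, then $b_1(X)=b_1(U)>0$.
\end{lemma}
\begin{proof}
Lemma \ref{lem-mobile} gives $\cO(U)=\C$ and $b_1(U)=b_1(X)$. After iterating, choose a saddle fixed point $x\in U$. Let $\cF\subsetneq T_U$ be an invariant integrable unipotent subbundle, and put $\mathcal N:=T_U/\cF$. We claim that $\mathcal N$ has a nowhere vanishing eigensection which is flat for the Bott connection.

Let $\cP\to U$ be the reduction of the frame bundle of $\mathcal N$ to its Tannaka group. Then $\cO(\cP)=\C$, and the Lie algebra $\mathfrak g\subset\operatorname{End}(\mathcal N_x)$ of this group consists of nilpotent matrices. The connection form is a morphism from the preimage foliation of $\cF$, which is a unipotent bundle on $\cP$, to $\operatorname{End}(\mathcal N_x)\otimes\cO_\cP$. So its image is a constant subspace $\mathfrak h\supset\mathfrak g$. Flatness shows that $\mathfrak h$ is a Lie subalgebra. We also get a $df_x$-equivariant surjection $\cF_x\to\mathfrak h/\mathfrak g$.

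Write $\mathfrak h=\bigoplus_{r>0}\mathfrak h_r$ according to the moduli of the eigenvalues of $\operatorname{Ad}(df_x)$. For $r\ne1$, the elements of $\mathfrak h_r$ shift weights and are therefore nilpotent. Also $\mathfrak h_1\subset\mathfrak g$, because $x$ is a saddle. Since $\bigcup\mathfrak h_r$ is closed under brackets, the Engel--Jacobson theorem shows that $\mathfrak h$ kills a non-zero subspace. An eigenvector of $df_x$ in that subspace extends to the required section.

Adding this section to $\cF$ gives a foliation of the same kind with rank one higher. Starting from $\cF=0$, we reach corank one. There, the dual of the flat section is a non-zero closed regular $1$-form on $U$. It is not exact, since $\cO(U)=\C$, so it gives a non-zero class in $H^1(U,\C)$.
\end{proof}

\section{Three estimates}
In this section, $W$ is a smooth projective variety of dimension $N\ge2$ over $k\cong\C$. For $A$ nef and big, let $\varepsilon(A)$ be its Seshadri constant at a very general point, and put $v(A):=(A^N)^{1/N}$. Both are monotone for $\le$. A $b$-dimensional subvariety $B$ through a very general point satisfies $A^b\cdot B\ge\varepsilon(A)^b$.

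\begin{proposition}\label{pro-gap}
Given $N$ and $C,R\ge1$, there is $c>0$ with the following property. If $\varepsilon(A)<c\,v(A)$, then $W$ has a rational fibration whose general fibre $B$ satisfies
$$0<b:=\dim B<N,\qquad A^b\cdot B\le v(A)^b/R,$$
and which is preserved by every semilinear birational map $g$ with $g^*A\le CA$.
\end{proposition}
\begin{proof}
After a perturbation, $A$ is an ample $\Q$-divisor. For the generic point $x$, let $B_t(x)$ be the intersection of all effective $\Q$-divisors $\Delta\sim_\Q A$ with $\operatorname{mult}_x\Delta>t$. Let $\tau$ be the supremum of such multiplicities. Spread $B_t(x)$ out in $W\times W$, and let $Z_t$ be the union of the components dominating both factors.

Differentiation with respect to $x$ shows that $\Delta$ has multiplicity at least $\operatorname{mult}_x\Delta-t$ along the fibre of $Z_t$ over $x$ \cite[Proposition 2.3]{EKL95}. Consequently, if $(x,y)$ and $(y,z)$ are generic points of subvarieties of $Z_t$ and $Z_s$ which dominate both factors, then $(x,z)\in Z_{t+s}$. Also $(g\times g)(Z_t)\subset Z_{(C+1)t}$, as one sees by adding to $g^*\Delta$ a fixed effective divisor in the class $(C+1)A-g^*A$.

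Let $N+b(t)$ be the largest dimension of a component of $Z_t$ containing the diagonal. For $\varepsilon(A)<t<\tau$, we have $0<b(t)<N$. By \cite{AI20}, $A^N\le N!\,\varepsilon(A)\tau^{N-1}$, so $\tau/v(A)$ is large when $c$ is small. Hence there is $t\ge Rv(A)$ with $(C+2)t<\tau$ and $b(t)=b((C+2)t)=:b$. Let $\Sigma\subset Z_t$ be a component realizing $b$.

If two irreducible relations contain the diagonal, then the image of any component of their fibre product which dominates the middle factor contains both relations. By the choice of $t$, it follows that $\Sigma\circ\Sigma=\Sigma$ generically, and that $(g\times g)(\Sigma)=\Sigma$. So $\Sigma_y\subset\Sigma_x$ for generic $(x,y)\in\Sigma$. These fibres have the same dimension and degree, so they are equal. They are irreducible, because all components of $\Sigma_y$ pass through $y$. Thus the $\Sigma_x$ are the fibres of an invariant fibration.

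Finally, $\Sigma_x$ is a component of $B_{2t}(x)$, and the divisors defining this locus have multiplicity at least $t$ along it. B\'ezout's inequality gives $t^{N-b}A^b\cdot\Sigma_x\le A^N$.
\end{proof}

For a movable class $\Xi$, let $\mu^\Xi_{\max}$ denote the maximal slope of a subsheaf. A \textit{tensor bundle} of $\cE$ is a finite sum of bundles $\cE^{\otimes i}\otimes\cE^{*\otimes j}$.

\begin{proposition}\label{pro-slope}
Let $\beta$ be ample, and put $\gamma:=\beta^{N-1}/\beta^N$. Let $\cE$ be a vector bundle whose Harder--Narasimhan slopes for $\gamma$ lie in $[-e,e]$, and such that $-\ch_2(\cE)\cdot\beta^{N-2}\le e^2\beta^N$. Suppose that $\Xi$ and $\kappa\gamma-\Xi$ are movable, where $\kappa>0$. Then every tensor bundle $\cV$ of $\cE$ satisfies
$$\mu^\Xi_{\max}(\cV)\le C\kappa e,$$
where $C$ depends only on $N$, the rank of $\cE$ and the type of $\cV$.
\end{proposition}
\begin{proof}
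Let $0<\eta<\kappa$. The classes $\Xi+\eta\gamma$ and $(2\kappa-\eta)\gamma-\Xi$ are positive on all non-zero pseudo-effective $(1,1)$-classes. So they contain closed strictly positive forms $\Gamma_0$ and $\Gamma_1$ (\cite{Tom10}, \cite[Appendix]{FX14}). Put $\Gamma:=\Gamma_0+\Gamma_1$.

We use the following case of \cite[Theorem 1.10]{FM}. Let $\Gamma$ be a closed strictly positive $(N-1,N-1)$-form with $\Gamma\cdot\beta=s\beta^N$, and suppose that $Ns\beta^{N-1}-[\Gamma]$ is positive on every prime divisor. Then some K\"ahler form $\omega\in\beta$ satisfies $\Gamma\wedge\omega=s\omega^N$. Here $[\Gamma]=s\beta^{N-1}$ with $s=2\kappa/\beta^N$, so the condition holds. We obtain $\Gamma_0\wedge\omega\le2\kappa\,\omega^N/\beta^N$.

The infimum of the Hermitian--Yang--Mills functional for $\omega$ is given by the Harder--Narasimhan slopes \cite{Sib15}. By the Chern--Weil formula, $\cE$ therefore has a metric whose curvature $F$ satisfies $\int|F|_\omega^2\,\omega^N/\beta^N\le Ce^2$. Curvature decreases in subsheaves. So, for $\mathcal S\subset\cV$,
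$$c_1(\mathcal S)\cdot(\Xi+\eta\gamma)\le C\int|F|_\omega\,\Gamma_0\wedge\omega\le C\kappa e.$$
Now let $\eta\to0$.
\end{proof}

Subscripts $1,2$ will indicate pull-backs from the two factors of $W\times W$.

\begin{proposition}[{cf.~\cite{OAI}}]\label{pro-frob}
Given $N$ and $c>0$, there is $\delta>0$ with the following property. Let $M$ be a line bundle on $W$, and put $Z:=\operatorname{Isom}(M_1,M_2)$. Let $\Theta$ be a $\Q$-divisor on $W$, and $A$ an ample class on a smooth blow-up, such that
$$A^N=1,\qquad\varepsilon(A)\ge c,\qquad\Theta\cdot A^{N-1}<\delta,\qquad\mu_{\max}^{A^{N-1}}(\Omega_W)<\delta.$$
Then there is no $l>0$ for which the sections of $l(\Theta_1+\Theta_2)$ on $Z$ separate $(2N+1)l$-jets at some point.
\end{proposition}
\begin{proof}
Take $\delta$ with $(N+3)\delta<\min\{1/2,(c/2)^{N-1}\}$. We may assume that $A$ is proportional to a rational class. Suppose that $l$ exists, and reduce modulo a large prime $p$. Let $J:=l\lceil p/l\rceil\Theta$, let $\mathrm{Fr}$ be the Frobenius morphism of $W$, and put $\cF:=\mathrm{Fr}_*\cO(J)$. Its rank is $r:=p^N$.

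The sections of $J_1+J_2$ on $Z$ form the space $\bigoplus_iH^0(J+iM)\otimes H^0(J-iM)$. By multiplying sections, we see that it surjects onto $\cO_z/\mathfrak m_z^{[p]}$ at some point $z$, say over $(x,y)$. This map respects the grading by $i$ modulo $p$. In degree zero, we get a surjection
$$\bigoplus_iH^0(\cF\otimes M^i)\otimes H^0(\cF\otimes M^{-i})\longrightarrow\cF_x\otimes\cF_y.$$
Choose $r^2$ pure tensors mapping to a basis. Their determinant $s$ is a non-zero section of $((\det\cF)^r\otimes M^j)\boxtimes((\det\cF)^r\otimes M^{-j})$ for some $j$.

On the diagonal, the chosen tensors become global sections of $\cF\otimes\cF$. We bound the number of these. The bundle $\mathrm{Fr}^*\cF$ has a filtration whose graded pieces are subbundles of $\Omega_W^{\otimes i}(J)$ for $0\le i\le N(p-1)$ \cite{Sun08}. By \cite[Section 2]{Lan04a} and the Ramanan--Ramanathan theorem, $\mu_{\max}(\Omega_W^{\otimes i})\le i(\delta+O(1/p))$. The bound of \cite{Lan04b} states that a torsion-free sheaf of rank at most $r$ has at most
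$$\text{rank}\cdot\big(\max(\mu_{\max},0)+O(\log(r+1))\big)^N$$
independent sections. Hence, for large $p$,
$$h^0(\cF\otimes\cF)=h^0\big(\mathrm{Fr}^*\cF\otimes\cO(J)\big)\le r\big((N+3)\delta p\big)^N\le r^2/2.$$

So the matrix defining $s$ has corank at least $r^2/2$ on the diagonal, and $s$ vanishes there to at least that order. For general $w$, multiply the restrictions of $s$ to $W\times\{w\}$ and $\{w\}\times W$. The factors $M^{\pm j}$ cancel. We obtain an effective divisor of multiplicity at least $r^2$ at $w$, in the class
$$2r\,c_1(\cF)=r^2\big(2J/p+(1-1/p)K_W\big).$$
Its $A$-degree is at most $r^2(N+3)\delta$. The Seshadri constant of the reduction of $A$ at a general point is at least $c/2$, so this degree is at least $r^2(c/2)^{N-1}$. This is a contradiction.
\end{proof}

\section{Almost flatness of the tangent bundle}\label{sec-curv}
In this section and the next, we keep Notation \ref{not-L} and assume the following.

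\medskip\noindent
\textbf{Hypothesis:} The numerical dimension $m$ of $D$ satisfies $0<2m<n$. There is $c>0$ such that $L^{\dim B}\cdot B\ge c\,a^m$ for all $a\ge1$ and all leaves $B$.
\medskip

The Hypothesis is preserved by extensions and covers. In particular, we may assume that $E$ has simple normal crossings. Put $\hL:=a^{-m/n}L$, so that $c\le\hL^n\le C$. Every proper leaf $B$ satisfies
\begin{equation}\label{eq-leaf}
\hL^{\dim B}\cdot B\ge c\,a^{m/n}.
\end{equation}
We always take $a$ large. When taking sections, we replace $\hL$ by a nearby ample $\Q$-divisor.

\begin{lemma}\label{lem-jets}
We have $\pm K_X\preceq C\hL$. Moreover, there is a big $\Q$-divisor $\Theta\preceq C\hL$ such that $\operatorname{Sym}^j\Omega_X\otimes\cO(j\Theta)$ is generically generated for all sufficiently divisible $j$.
\end{lemma}
\begin{proof}
By \eqref{eq-leaf} and Proposition \ref{pro-gap}, $\varepsilon(\hL)\ge c$. So for large $j$ there is $l\le Cj$ such that $l\hL$ separates $2j$-jets at the generic point. The determinant of the jet bundle gives $K_X+C\hL\ge0$. Lemma \ref{lem-order}(1) then gives the first assertion.

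Let $\xi$ be the tautological class on the space $\mathbb P(\Omega_X)$ of tangent lines. A tangent line determines an ideal $I=(x_1^2,x_2,\dots,x_n)$. The quotients $\cO(l\hL)/I^j$ form a vector bundle on $\mathbb P(\Omega_X)$, which is generated by global sections over the generic point of $X$. Its first Chern class divided by its rank is
$$u_1\xi+u_2(K_X-\xi)+l\hL,$$
where $u_1\sim2j/(n+1)$ and $u_2\sim j/(n+1)$ are the mean exponents of $x_1$ and $x_2$ in the monomials outside $I^j$. Thus a multiple of $\xi+\Theta$ is free over the generic point, for some $\Theta\preceq C\hL$. Enlarging $\Theta$ by $C\hL$ gives the second assertion.
\end{proof}

Let $\pi:W\to X$ be an equivariant morphism of systems whose geometric generic fibre is a point or a flag variety of Picard number one. Let $d$ be the dimension of this fibre, and put $N:=n+d$. Let $E_W$ be the sum of the finitely many periodic prime divisors of $W$ which do not dominate $X$. We again call a movable class $\Xi$ \textit{admissible} if $E_W\cdot\Xi=0$.

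Put $\overline\mu^{\,\Xi}:=\limsup\mu_{\max}^{\Xi'}$, where the movable class $\Xi'$ tends to $\Xi$. For admissible $\Xi$, this number does not change when a sheaf is modified along $E_W$.

\begin{proposition}\label{pro-flat}
Let $\cV$ be an invariant torsion-free subquotient of a tensor bundle of $T_X$. Then every admissible class $\Xi$ on $W$ satisfies
$$\overline\mu^{\,\Xi}(\pi^*\cV)\le C\delta_a\,\hL\cdot\Xi,\qquad\text{where }\ \delta_a:=a^{m/n-1/2}\to0.$$
\end{proposition}
\begin{proof}
Put $\Lambda:=D^m\cdot H^{n-m-1}$. As $a\to\infty$, the functional $\deg$ tends to a positive multiple of $\Lambda$. On finite covers of $X$, which need not be equivariant in this proof, we divide intersection numbers by the degree of the cover. For a rational section $s$ of a bundle on $X$, defined over $\overline{k(X)}$, let $p(s)$ be the $\Lambda$-degree of its polar divisor \textit{away from $E$}.

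\smallskip\noindent
\textbf{Step 1. Bases with few poles.}
Let $s\ne0$ be such a section of $\cO_X$ or of $\cO(\pm K_X)$. Push its divisor forward to $X$, apply Lemma \ref{lem-order}(2), (3) and Lemma \ref{lem-jets}, and let $a\to\infty$. We find that
\begin{equation}\label{eq-zeros}
\text{the zeros of $s$ away from $E$ have $\Lambda$-degree at most }Cp(s).
\end{equation}
For a function $s$, apply this to $s$ minus a general constant. It follows that the \textit{whole} polar divisor of $s$ has $\Lambda$-degree at most $Cp(s)$.

We claim that, for every $w>0$, there is a basis of $T_X\otimes\overline{k(X)}$ consisting of vectors with $p\le w$. We call it a \textit{$w$-basis}.

By Lemma \ref{lem-jets}, choose sections $s_1,\dots,s_n$ of $\operatorname{Sym}^j\Omega_X(j\Theta)$ with non-zero resultant, and a non-zero section $u$ of $j\Theta$. The resultant is a section of $j^n(K_X+n\Theta)$. By Lemma \ref{lem-order}(3), its zeros away from $E$ have $\Lambda$-degree at most $Cj^na^{-m/n}$. For general constants $c_i$, the equations $s_i(t)=c_iu$ have $j^n$ solutions $t$, all outside any prescribed hyperplane. By Poisson's formula, $\operatorname{Res}(s_1,\dots,s_n)\prod_t(y_0+\langle y,t\rangle)$ has regular coefficients. By Gauss's lemma, the sum of the polar divisors of the solutions is therefore bounded by the divisor of the resultant. Hence some solution has $p(t)\le Ca^{-m/n}$. The claim follows by taking $a$ large and choosing the vectors successively.

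\smallskip\noindent
\textbf{Step 2. A modification of $T_X$ along $E$.}
By Cramer's rule and Step 1, the entries of the transition matrix between two $w$-bases have polar divisors of total $\Lambda$-degree $O(w)$.

Let $E_i$ be a component of $E$ with $E_i\cdot\Lambda>0$, and let $\mathbb K$ be the completion of $k(X)$ at $E_i$. Each conjugate of a $w$-basis is orthonormal for a unique norm on $T_X\otimes\overline{\mathbb K}$. So a $w$-basis defines a finitely supported Galois-invariant probability measure on the building of norms. The mean distance between two such measures is $O(w)$.

The building over a finite Galois extension of $\mathbb K$ is a complete CAT(0) space, so each measure has a Galois-invariant barycentre. The residue characteristic is zero, so tame descent \cite{Pra01} places this barycentre in the building over $\mathbb K$. By convexity of the distance, the barycentres converge as $w\to0$ to a norm $\|\cdot\|_i$. Its mean distance to the conjugates of any $w$-basis is $O(w)$.

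Fix a $k(X)$-rational orthogonal basis for each $\|\cdot\|_i$, and approximate its weights within $w$ by rational numbers. Let $X_1\to X$ be a smooth Kawamata cover clearing their denominators. The unit balls define a reflexive sheaf $\cE$ on $X_1$, equal to the pull-back of $T_X$ away from these $E_i$. It has two properties, with constants independent of $w$.
\begin{enumerate}
\item[(a)] In codimension one, $\cE$ is generated by line subsheaves whose classes are pulled back from a bounded subset of $N^1(X)_{\mathbb R}$. The class $c_1(\cE)$ is also pulled back from a bounded set.
\item[(b)] On a finite normal cover of $X_1$, we have $\cO(-\Delta)^n\subset\cE\subset\cO(\Delta)^n$ in codimension one, where $\Delta$ is effective and $\Delta\cdot\Lambda=O(w)$.
\end{enumerate}
For (a), saturate a fixed finite list of rational vector fields which contains the orthogonal bases and generates $T_X$ elsewhere. For (b), use a $w$-basis together with \eqref{eq-zeros} and the distance estimate.

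\smallskip\noindent
\textbf{Step 3. Chern classes.}
By (a), the twist $\cE\langle CH\rangle$ is nef on general complete intersection surfaces. Its Chern classes satisfy $0\le c_2\le c_1^2$ there. So all the numbers $\ch_2(\cE)\cdot D^jH^{n-2-j}$ are bounded. By (b), $c_1(\cE)\cdot\Lambda=O(w)$. We claim that
\begin{equation}\label{eq-ch2}
-\ch_2(\cE)\cdot D^mH^{n-m-2}\le O(w).
\end{equation}

Restrict to a general complete intersection surface whose normalized class approximates $D^mH^{n-m-2}$. Pass to a resolution of its preimage in the cover of (b), and pull $\Delta$ back numerically. On a blow-up of $\mathbb P(\cE)$, the generic trivialization gives a morphism to $\mathbb P^{n-1}$. Let $P$ be its hyperplane class and $\xi$ the tautological class. The classes $B_1:=\xi+CH$ and $B_0:=P+CH$ are nef, and $-\Delta\le B_1-B_0\le\Delta$.

Put $t_i:=(B_1-B_0)B_1^iB_0^{n-i}$. The Hodge index inequality, applied to $B_1-B_0$ and $H$, gives
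$$t_{i+1}-t_i=(B_1-B_0)^2B_1^iB_0^{n-1-i}\le O(w^2).$$
Also $t_n\ge-\Delta\cdot(c_1(\cE)+nCH)\ge-O(w)$, by (a). Therefore
$$c_1^2-c_2+(n+1)C\,c_1\cdot H=B_1^{n+1}-B_0^{n+1}=\sum_{i=0}^nt_i\ge-O(w).$$
Since $c_1\cdot H=O(w)$, and hence $c_1^2\le O(w^2)$, this proves \eqref{eq-ch2}.

Now choose $w=1/a$. Expanding the powers of $L=H+aD$, we get
\begin{equation}\label{eq-chern}
|\deg c_1(\cE)|\le C/a,\qquad-\ch_2(\cE)\cdot L^{n-2}/L^n\le C/a.
\end{equation}

\smallskip\noindent
\textbf{Step 4. Passing to $W$.}
Fix an ample divisor $A$ on $W$. Put $\beta:=L+\epsilon A$ and $\gamma:=\beta^{N-1}/\beta^N$, where $\epsilon$ is small in terms of $a$ and $\Xi$. Let $W_1$ be a resolution of the main component of $W\times_XX_1$ on which the pull-back of $\cE$ modulo torsion is a vector bundle $\cE_1$.

Let $\mathcal Q$ be a quotient of $\cE_1$, and expand $c_1(\mathcal Q)\cdot\beta^{N-1}$ in powers of $\epsilon$. The coefficient of $\epsilon^{d-1}$ is non-negative, because $\cE_1$ is trivial on general fibres. The coefficient of $\epsilon^d$ is at least $-C(wa^m+a^{m-1})$. Here we use (b) for the term containing $D^m$, and (a) for the others. The higher coefficients are bounded below independently of $\mathcal Q$. With \eqref{eq-chern}, this shows that all Harder--Narasimhan slopes of $\cE_1$ are $O(1/a)$. Also $-\ch_2(\cE_1)\cdot\beta^{N-2}/\beta^N\le C/a$ for small $\epsilon$.

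Next we dominate $\Xi$. Any pseudo-effective class on $W$ has the form $\Delta=\pi^*\Delta_0+sA$ modulo the components of $E_W$, with $s\ge0$. If $d=0$, we take $s=0$. Lemma \ref{lem-order}(2), applied to $\pi_*(\Delta\cdot A^d)$, gives
$$\Delta\cdot\Xi\le C(L\cdot\Xi)\,\frac{\Delta\cdot A^dL^{n-1}}{L^n}+C's,$$
where $C'$ may depend on $a$ and $\Xi$. On the other hand,
$$\Delta\cdot\gamma\ge c\Big(\frac{\Delta\cdot A^dL^{n-1}}{L^n}+\frac s\epsilon\Big).$$
Fix $\eta>0$ and put $\kappa:=C(L\cdot\Xi+\eta)$, with $C$ large. For small $\epsilon$, the class $\kappa\gamma-\Xi'$ is then movable for all $\Xi'$ near $\Xi$.

Pull back to $W_1$ and perturb $\beta$ to an ample class. Proposition \ref{pro-slope}, with $e=Ca^{-1/2}$, proves the assertion for tensor bundles and their subsheaves.

Finally, the case $W=X$ shows that an invariant subsheaf $\cV'$ of a tensor bundle has $c_1(\cV')\preceq C\delta_a\hL$. By Lemma \ref{lem-order}(1), also $-c_1(\cV')\preceq C\delta_a\hL$. The assertion for a subquotient $\cV''/\cV'$ follows by taking preimages of subsheaves.
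\end{proof}

\section{Triangularity}\label{sec-tri}
\begin{theorem}\label{thm-tri}
A hyperbolic system satisfying the Hypothesis is triangular.
\end{theorem}

\begin{proof}
The differential of $f$ acts on the frame bundle of $X$. Among all irreducible periodic subvarieties of this bundle which dominate $X_{k'}$, for all extensions $k'$, choose one of least dimension and call it $\cP$. After passing to an extension, an iterate and a cover, we may assume that $k'=k$, that $\cP$ is invariant, and that its generic fibre over $X$ is geometrically irreducible.

\begin{claim}\label{claim-hull}
Over an invariant open set, $\cP$ is a torsor under a connected $\sigma$-stable subgroup $G\subset\mathrm{GL}_n$. Periodic rational functions on $\cP$ and on $\cP\times\cP$ are constant.
\end{claim}

\noindent\textbf{Proof of Claim \ref{claim-hull}:}
By Lemma \ref{lem-mobile}, the fixed field of $k(X)$ is $k^\sigma$. In any extension of difference fields, the fixed elements are linearly disjoint from the smaller field over its fixed field. Therefore, if $u$ is a tuple of fixed elements in a difference field containing $k(X)$, then $k(u)$ and $k(X)$ are linearly disjoint over $k$.

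Apply this to the matrix $u$ relating the two frames at the generic point of $\cP\times_X\cP$. Over $\overline{k(u)}$, the invariant set $\cP\cap\cP u^{-1}$ dominates $X$, so it equals $\cP$ by minimality. Thus the stabilizer $G$ of $\cP$ is transitive on the generic fibre.

Likewise, the generic level set of a non-constant periodic function on $\cP$ would contradict minimality. This remains true after any extension, which gives the assertion for $\cP\times\cP$. \qed

\medskip
The group $G$ is defined over $k^\sigma$. So each subgroup and representation used below can be defined over the fixed field of an iterate. If $G$ is unipotent, then $X$ is triangular. Suppose that it is not.

\smallskip\noindent
\textbf{Step 1. A flag bundle.}
If $G$ is solvable, put $Q:=G$. Otherwise, let $Q$ be a maximal parabolic subgroup. By Chevalley's theorem, or by the Lie--Kolchin theorem if $Q=G$, there is a line in a sum of tensor powers of $k^n$ whose stabilizer in $G$ is $Q$, and on which $Q$ acts non-trivially. Let $\pi:W\to X$ be a system birational to $\cP/Q$, and $M$ the dual of the associated line bundle. Then $M$ is ample on the fibres $G/Q$, and its $\mathbb G_m$-bundle $M^\times$ is birationally a quotient of $\cP$. Put $d:=\dim G/Q$, $N:=n+d$ and $Z:=\operatorname{Isom}(M_1,M_2)$. We record two facts.
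\begin{enumerate}
\item[(i)] After any extension, neither $W$ nor $M^\times$ has a proper periodic subvariety dominating $X$.
\item[(ii)] An invariant foliation tangent to the fibres of $W\to X$ is $G$-invariant on those fibres. The same holds for $Z\to X\times X$ and the group $G\times G$.
\end{enumerate}
Fact (i) is the minimality of $\cP$. Fact (ii) follows from Claim \ref{claim-hull}, by expressing the foliation in the frames of $\cP$.

Fix a large even integer $q$, and then take $a$ large in terms of $q$. From now on, $c$ and $C$ are also independent of $q$. On $W$ we use $\preceq$ with respect to $E_W$. By Proposition \ref{pro-flat} and duality, $\hL/2+jM$ is big modulo $E_W$ for $0<j\le2q$. Put
$$\beta:=\hL+qM.$$

\smallskip\noindent
\textbf{Step 2. A polarization of $W$.}
Let $A\preceq\beta$ be an ample $\Q$-divisor on a blow-up of $W$, and let $\phi$ be its volume on a general fibre of $\pi$. We claim that
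\begin{equation}\label{eq-vol}
A^N\le C\phi\le Cq^d.
\end{equation}
The second inequality is clear. For the first, put $\cV:=\pi_*M$. Over an invariant open set, $\pi_*M^l$ is a direct summand of $\cV^{\otimes l}$. Maximal slopes are additive under tensor products \cite{GKP16}. So Proposition \ref{pro-flat} shows that $\pi_*\cO(jA)$ has slope at most $Cj\,\hL\cdot\gamma$ for every admissible class $\gamma$ on $X$. By Grothendieck--Riemann--Roch and duality, $\pi_*(A^{d+1})\preceq C\phi\hL$. Lemma \ref{lem-order}(3) gives $A^{d+1}\cdot\hL^{n-1}\le C\phi$. The log-concavity of $i\mapsto A^{d+i}\cdot\hL^{n-i}$ now proves \eqref{eq-vol}.

In particular, $\vol(\beta+tE_W)$ has a finite limit as $t\to\infty$. Choose Fujita approximations $A$ of $\beta+tE_W$ whose volumes tend to this limit. By the orthogonality estimate of \cite{BDPP13}, we can also arrange that
\begin{equation}\label{eq-orth}
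(\beta+tE_W)\cdot A^{N-1}\le2A^N.
\end{equation}
A subsequence of the classes $A^{N-1}$ then converges on $W$ to an admissible class. Away from $E_W$, the sheaf $\Omega_W$ is an extension of a subsheaf of $\pi^*(\operatorname{ad}\cP)^*$ by $\pi^*\Omega_X$. By Proposition \ref{pro-flat}, we can fix $t$ and $A$ such that
\begin{equation}\label{eq-omega}
\mu_{\max}^{A^{N-1}}(\Omega_W)\le C\delta_aA^N.
\end{equation}

Let $P\preceq\beta$ be nef on a blow-up. Then $(A+P)^N\le CA^N$, so $P\le CA$ by Siu's inequality. In particular, $f^*A\le CA$ and $\hL\le CA$. The bundle $M$ is a quotient of a sum of tensor powers of $\pi^*\Omega_X$. Hence, by Lemma \ref{lem-jets}, a multiple of $M+C\Theta$ is free over the generic point of $X$. Its normalized moving part is also at most $CA$. It follows that $\varepsilon(A)\ge c$ and $\phi\ge c$.

Put $s:=v(A)$, so that $c\le s\le Cq^{d/N}$. We claim that
\begin{equation}\label{eq-sesh}
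\varepsilon(A)\ge cs.
\end{equation}
Otherwise, Proposition \ref{pro-gap} gives a proper leaf $B$ of $W$ with $A^b\cdot B\le s^b/R$, for $R$ as large as we wish. Since $\varepsilon(A)\ge c$ and $\hL\le CA$, the image of $B$ in $X$ has $\hL$-degree bounded in terms of $q$. By \eqref{eq-leaf}, this image is $X$ or a point. The first case contradicts (i). In the second case, (ii) and the maximality of $Q$ show that $B$ is a whole fibre of $\pi$. Then $\phi\le s^d/R$, which contradicts \eqref{eq-vol} and $\phi\ge c$.

\smallskip\noindent
\textbf{Step 3. A polarization of $Z$.}
Choose non-zero sections $s_\pm$ of $j(\beta+tE_W\pm\frac q2M)$. The expression
$$u:=\frac{s_+(w_1)\,s_-(w_2)}{s_-(w_1)\,s_+(w_2)}$$
is a rational function on $Z$, of degree $jq$ on the $\mathbb G_m$-orbits. Let $\Pi$ be $1/j$ times the class of its fibres, on a projective model where $u$ is a morphism. Put $A_Z:=A_1+A_2+\Pi$. Then $v:=v(A_Z)$ is comparable to $s(q/s)^{1/(2N+1)}$.

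The class $A_Z$ is $\mathbb G_m$-invariant. Moreover, $(f\times f)^*u/u=h(w_1)/h(w_2)$ for a function $h$ whose polar divisor is $\preceq Cj\beta$. Hence $(f\times f)^*A_Z\le CA_Z$.

\begin{claim}\label{claim-Z}
$\varepsilon(A_Z)\ge cv$.
\end{claim}

Assume the claim for the moment. Put $\Theta':=C(\beta+tE_W)/v$, with $C$ large. Then, for some $l$, the sections of $l(\Theta'_1+\Theta'_2)$ on $Z$ separate $(2N+1)l$-jets at a general point. Apply Proposition \ref{pro-frob} with the polarization $A/s$, whose Seshadri constant is at least $c$ by \eqref{eq-sesh}. By \eqref{eq-orth}, the degree of $\Theta'$ is at most $Cs/v$, which is small for large $q$. By \eqref{eq-omega}, the maximal slope of $\Omega_W$ is at most $C\delta_as$, which is small for large $a$. This contradiction proves the theorem.

\smallskip\noindent
\textbf{Proof of Claim \ref{claim-Z}:}
Suppose that the claim fails. Proposition \ref{pro-gap} gives a fibration of $Z$, invariant under $f\times f$ and $\mathbb G_m$, whose geometric generic fibre $B$ satisfies $A_Z^b\cdot B\le v^b/R$ with $R$ large. We distinguish three cases.

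First, suppose that $B$ is a union of $\mathbb G_m$-orbits. Then \eqref{eq-sesh} gives $A_Z^b\cdot B\ge cqs^{b-1}\ge cv^b$, a contradiction.

Second, suppose that it is not, and that $B\to X\times X$ has positive-dimensional general fibres. By (ii), these fibres project to the leaves of a non-zero homogeneous foliation of $G/Q\times G/Q$. Such a leaf contains one of the factors $G/Q$. So we obtain a flat connection on the ample bundle $M|_{G/Q}$, which is impossible.

Third, suppose that $B$ is generically finite over its image $B'\subset X\times X$. As in Step 2, the $(\hL_1+\hL_2)$-degree of $B'$ is bounded in terms of $q$. By \eqref{eq-leaf}, the image of either projection $B'\to X$ is a point or $X$, and the same is true of the components of its generic fibre.

If such a fibre is $X$, then the corresponding fibre of $B$ is $n$-dimensional and dominates $X$. For $d>0$, its image in $W$ contradicts (i). For $d=0$, it is a proper subvariety of $M^\times$ after an extension, again contradicting (i).

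So $B'$ is generically finite over both copies of $X$. By Lemma \ref{lem-leaf}, its tangent spaces define an invariant rational isomorphism $(T_X)_1\cong(T_X)_2$ on a cover of $X\times X$. Extend $k$ to the algebraic closure of the function field of the second copy of $\cP$. Then $(T_X)_2$ has an invariant frame, and hence so does a cover of $X$. By minimality, $\dim\cP=n$ and $G$ is trivial, contrary to our assumption.
\end{proof}

\section{Abelian leaves, Proofs of Theorems \ref{thm-main} and \ref{thm-ksc}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume that $X$ is smooth. Replace it by a factor of a cover which has the same first dynamical degree $\lambda$ and the least possible dimension. By the product formula, $f$ remains cohomologically hyperbolic. Moreover,
\begin{equation}\label{eq-min}
\text{every factor of smaller dimension of a cover of $X$ has }\lambda_1<\lambda.
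\end{equation}

Let $F$ be a leaf of least dimension $d$. By Lemma \ref{lem-leaf}, we may assume that $F$ is the geometric generic fibre of an equivariant morphism $X\to Y$, where $Y$ may be a point. By \eqref{eq-min} and the product formula, $\lambda_1(F)=\lambda>\lambda_1(Y)$. In particular, $d\ge2$. Let $H_Y$ be the pull-back of an ample divisor on $Y$.

\smallskip\noindent
\textbf{Step 1.} Suppose that $F$ is not triangular. We show that case (2) holds with $V=X$.

Let $D\ne0$ be a nef class on $X$ with $f^*D=\lambda D$. Then $D|_F\ne0$. Indeed, otherwise Siu's inequality for $H+tH_Y$ gives $D\le CH_Y$ as $t\to\infty$, and hence $\lambda\le\lambda_1(Y)$.

The only leaf of $F$ is $F$ itself. By Theorem \ref{thm-tri}, $D|_F$ therefore has numerical dimension at least $d/2$. So at least $d/2$ multipliers of $F$ equal $\lambda$. The same argument for a leading nef eigenclass of $f^{-1}$ on $F$ shows that at least $d/2$ multipliers equal the smallest one. Since their product is $1$, the multipliers of $F$ are $\lambda$ and $\lambda^{-1}$, each occurring $m:=d/2$ times. As $\lambda$ is not a multiplier of $Y$, both $D$ and $D|_F$ have numerical dimension $m$.

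Suppose that $Y$ is not a point, so that $2m<n$. Let $B$ be a leaf of $X$, of dimension $b$. It comes from a fibration $X'\to S$ on a cover. By \eqref{eq-min}, the map $X'\to S\times Y$ is not generically finite onto its image. So its generic fibre gives a leaf, and the minimality of $d$ shows that $B$ is generically a union of fibres of $X\to Y$. Thus
$$L^b\cdot B\ge c\,L^d\cdot H_Y^{b-d}\cdot B\ge c\,L^d\cdot F\ge c\,a^m,$$
with $c$ independent of $B$. So $X$ satisfies the Hypothesis. By Theorem \ref{thm-tri}, $X$ is triangular, and hence so is $F$, a contradiction. Therefore $X=F$.

\smallskip\noindent
\textbf{Step 2.} From now on, $F$ is triangular. We show that a cover of $F$ is birational to an abelian variety.

We may assume that $E$ has simple normal crossings. Put $U:=X\setminus E$, and let $Y_0\subset Y$ be the invariant open set over which $(X,E)$ is log smooth. After any extension, a periodic divisor of $F$ lies over $E$, because otherwise it would be a smaller leaf. This applies to the branch divisor of a cover on which $F$ has a triangular basis. It also applies to the divisors of the invariant sections of the graded pieces of the resulting flag. So $U_F$ has a finite \'etale cover whose cotangent bundle is unipotent outside a set of codimension two.

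By specialization, the same holds for $U_y$, for general $y\in Y_0$. By Lemma \ref{lem-saddle}, we can take $y$ periodic. An iterate of $f$ lifts to this cover of $U_y$, and is cohomologically hyperbolic by the product formula. The filtration of the cotangent bundle by successive global sections is canonical, so this bundle is unipotent on an invariant open set. By Lemma \ref{lem-unip}, the cover has positive first Betti number.

By topological local triviality, $U_F$ has a characteristic finite \'etale cover with $b_1>0$. Let $\widetilde F\to F$ be the corresponding cover over $k:=\overline{\C(Y)}$, and $\Gamma$ its Galois group. Lemma \ref{lem-mobile}(2) gives $b_1(\widetilde F)>0$.

The Albanese map of $\widetilde F$ is generically finite onto its image, by the minimality of $d$. It is surjective: otherwise Ueno's theorem gives a factor of general type, whose pluricanonical map contradicts Lemma \ref{lem-mobile}(1). Its Stein factorization is \'etale, because a branch divisor would be nef and invariant. Hence $\widetilde F$ is birational to a torsor $A$ under an abelian variety.

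\smallskip\noindent
\textbf{Step 3.} We show that this abelian variety is defined over $\C$.

The Albanese varieties of the covers $\widetilde F_y$, polarized by means of $H$, define a morphism from $Y_0$ to a moduli space of abelian varieties. A power of the Hodge line bundle is very ample on the Baily--Borel compactification. Its pull-back to $Y_0$ does not depend on the polarization, and is therefore $f$-invariant.

The corresponding mobile class $M$ on $Y$ thus satisfies $f^{j*}M=M+jE'$ for all $j\in\mathbb Z$, where $E'$ is a combination of invariant divisors. These classes are all pseudo-effective, so $E'\equiv0$. By Lemma \ref{lem-mobile}(1), $M\equiv0$. Hence the moduli map is constant, and $A$ is a torsor under $A_0\otimes_\C k$ for a complex abelian variety $A_0$.

\smallskip\noindent
\textbf{Step 4.} We construct the factor $V$.

Let $\mathcal G$ be the group of automorphisms of $k(\widetilde F)$ which extend a power of $f$ on $\C(X)$. It normalizes $\Gamma$ and acts semilinearly on $A$. Taking linear parts gives a homomorphism $\mathcal G\to\operatorname{Aut}(A_0)$, under which $\operatorname{Gal}(k(\widetilde F)/\C(X))$ has finite image. The identity component of $A_0^\Gamma$ is $\mathcal G$-stable. By the minimality of $d$, it is either $0$ or $A_0$.

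In the first case, the map $x\mapsto\sum_{\gamma\in\Gamma}(x-\gamma x)$ from $A$ to $A_0\otimes k$ is $\mathcal G$-equivariant. Its linear part is multiplication by $|\Gamma|$. So $V:=A_0$ is a factor of a cover $X'$ of $X$, and $X'\to V\times Y$ is generically finite.

In the second case, $\Gamma$ acts by translations. The kernel of the Galois action on $A_0$ defines a cover $X'$ on which the monodromy of $H^1(F_y)$ is trivial. By Deligne's invariant cycle theorem, the fibres $F_y$ map generically finitely into $V:=\operatorname{Alb}(X')$. The Albanese map of $X'$ is surjective, as in Step 2.

In both cases, $X'\to V\times Y$ is generically finite onto its image. Since $\lambda_1(Y)<\lambda$, we get $\lambda_1(V)=\lambda$. So case (1) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ksc}]
We may replace $f$ by an iterate. Apply Theorem \ref{thm-main} over $\C$. By spreading out and specializing, we may assume that the diagram $X\leftarrow X'\to V$ is defined over $\overline\Q$. This does not change intersection numbers, and hence does not change dynamical degrees.

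Let $x$ have a Zariski dense orbit. Choose a lift $x'\in X'(\overline\Q)$, and let $z\in V(\overline\Q)$ be its image. Both have Zariski dense orbits. The arithmetic degree of a dense orbit can be computed along a subsequence with any big divisor \cite[Section 2.2]{SXY}. So
$$\alpha_f(x)=\alpha_{f'}(x')\ge\alpha_g(z).$$

In case (1), $\alpha_g(z)=\lambda$ by \cite{KS16b,Sil17}. In case (2), $\lambda$ is the only multiplier which is at least $1$, so $\alpha_g(z)=\lambda$ by \cite[Theorem 1.1]{SXY}. Since $\alpha_f(x)\le\lambda_1(f)=\lambda$ by \cite{KS16b}, the theorem follows.
\end{proof}

\begin{thebibliography}{BDPP13}
\bibitem[AI20]{AI20} F. Ambro and A. Ito, \textit{Successive minima of line bundles}, Adv. Math. 365 (2020).
\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \textit{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
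\bibitem[CH99]{CH99} Z. Chatzidakis and E. Hrushovski, \textit{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999).
\bibitem[Dan20]{Dan20} N.-B. Dang, \textit{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. 121 (2020).
\bibitem[DT08]{DT08} H. De Th\'elin, \textit{Sur les exposants de Lyapounov des applications m\'eromorphes}, Invent. Math. 172 (2008).
\bibitem[DN11]{DN11} T.-C. Dinh and V.-A. Nguy\^en, \textit{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).
\bibitem[DS04]{DS04} T.-C. Dinh and N. Sibony, \textit{Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J. 123 (2004).
\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, \textit{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem[FM]{FM} H. Fang and B. Ma, \textit{On a fully nonlinear elliptic equation with differential forms}, arXiv:2309.15451.
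\bibitem[FX14]{FX14} J. Fu and J. Xiao, \textit{Relations between the K\"ahler cone and the balanced cone of a K\"ahler manifold}, Adv. Math. 263 (2014).
\bibitem[GKP16]{GKP16} D. Greb, S. Kebekus and T. Peternell, \textit{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
\bibitem[HK03]{HK03} J.-M. Hwang and J. Keum, \textit{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).
\bibitem[Kat80]{Kat80} A. Katok, \textit{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).
\bibitem[Kaw08]{Kaw08} S. Kawaguchi, \textit{Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint}, Amer. J. Math. 130 (2008).
\bibitem[KS16a]{KS16a} S. Kawaguchi and J. H. Silverman, \textit{On the dynamical and arithmetic degrees of rational self-maps of algebraic varieties}, J. Reine Angew. Math. 713 (2016).
\bibitem[KS16b]{KS16b} S. Kawaguchi and J. H. Silverman, \textit{Dynamical canonical heights for Jordan blocks, arithmetic degrees of orbits, and nef canonical heights on abelian varieties}, Trans. Amer. Math. Soc. 368 (2016).
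\bibitem[Lan04a]{Lan04a} A. Langer, \textit{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Lan04b]{Lan04b} A. Langer, \textit{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. 124 (2004).
\bibitem[Laz04]{Laz04} R. Lazarsfeld, \textit{Positivity in algebraic geometry I, II}, Springer, 2004.
\bibitem[LS21]{LS21} J. Lesieutre and M. Satriano, \textit{Canonical heights on hyper-K\"ahler varieties and the Kawaguchi--Silverman conjecture}, Int. Math. Res. Not. (2021).
\bibitem[MW]{MW} Y. Matsuzawa and L. Wang, \textit{Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps}, Trans. Amer. Math. Soc. 377 (2024).
\bibitem[Nak04]{Nak04} N. Nakayama, \textit{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.
\bibitem[Nor82]{Nor82} M. V. Nori, \textit{The fundamental group-scheme}, Proc. Indian Acad. Sci. Math. Sci. 91 (1982).
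\bibitem[OAI]{OAI} OpenAI, \textit{Log abundance in characteristic zero}, preprint, 2026, github.com/openai/math.
\bibitem[PZ03]{PZ03} A. Pillay and M. Ziegler, \textit{Jet spaces of varieties over differential and difference fields}, Selecta Math. 9 (2003).
\bibitem[Pra01]{Pra01} G. Prasad, \textit{Galois-fixed points in the Bruhat--Tits building of a reductive group}, Bull. Soc. Math. France 129 (2001).
\bibitem[Sib15]{Sib15} B. Sibley, \textit{Asymptotics of the Yang--Mills flow for holomorphic vector bundles over K\"ahler manifolds: the canonical structure of the limit}, J. Reine Angew. Math. 706 (2015).
\bibitem[Sil17]{Sil17} J. H. Silverman, \textit{Arithmetic and dynamical degrees on abelian varieties}, J. Th\'eor. Nombres Bordeaux 29 (2017).
\bibitem[SXY]{SXY} J. Song, J. Xie and S. Yang, \textit{Arithmetic degrees are cohomological Lyapunov multipliers}, arXiv:2507.17643.
\bibitem[Sun08]{Sun08} X. Sun, \textit{Direct images of bundles under Frobenius morphism}, Invent. Math. 173 (2008).
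\bibitem[Tom10]{Tom10} M. Toma, \textit{A note on the cone of mobile curves}, C. R. Math. 348 (2010).
\bibitem[Xie]{Xie} J. Xie, \textit{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.
\bibitem[Zha16]{Zha16} D.-Q. Zhang, \textit{$n$-dimensional projective varieties with the action of an abelian group of rank $n-1$}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[Zho]{Zho} G. Zhong, \textit{Existence of the equivariant minimal model program for compact K\"ahler threefolds with the action of an abelian group of maximal rank}, arXiv preprint, 2022.
\end{thebibliography}

\end{document}
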